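\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\title{Frames of translates and $\Lambda(p)$-sets for $p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Whether a subfamily of regularly spaced translates has a lower frame bound is closely tied to the $\Lambda(2)$ property of its index set. We construct a set of positive integers which is a $\Lambda(p)$-set for every $p<2$ but is not a $\Lambda(2)$-set. In particular, no $\Lambda(p)$ condition with $p<2$ implies the $\Lambda(2)$ condition. The main tool is an entropy inequality of Brascamp--Lieb type on tori, in which the dimension condition is needed only for subspaces of bounded dimension. As an application we obtain families of translates which have a lower $\ell_q$-estimate for every $q>2$ and are not frame sequences.
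\end{abstract}

\maketitle

\section{Preliminaries}

Let $\T=\R/\Z$. If $\Lambda\subset\Z^m$, a \emph{$\Lambda$-polynomial} is a trigonometric polynomial on $\T^m$ with spectrum in $\Lambda$. Following Rudin \cite{Ru}, for $1<p<\infty$ we call $\Lambda$ a \emph{$\Lambda(p)$-set} if there is a constant $C$ with
\[
\|f\|_p\le C\|f\|_1\qquad\text{for all $\Lambda$-polynomials } f .
\]
The condition becomes stronger as $p$ increases.

These sets arise in the study of frames of translates. For $\phi\in L^2(\R)$ and $b>0$ put $\tau_x\phi=\phi(\cdot-x)$ and $\Phi_b(\xi)=\sum_{l\in\Z}|\hat\phi((\xi+l)/b)|^2$. Then
\begin{equation}\label{eq:id}
\Big\|\sum_{n\in\Lambda}c_n\tau_{nb}\phi\Big\|^2
=\frac1b\int_\T\Big|\sum_{n\in\Lambda}c_ne^{-2\pi in\xi}\Big|^2\Phi_b(\xi)\,d\xi .
\end{equation}
Casazza, Christensen and Kalton \cite{CCK} used this identity to study when $(\tau_{nb}\phi)_{n\in\Lambda}$ is a \emph{frame sequence}, that is, a frame for its closed span. They showed that for $\Lambda\subset\N$ such a family must be a Riesz basis for its closed span. They obtained upper bounds from the $\Lambda(p)$ property with $p>2$, and lower bounds by comparing the density of $\Lambda$ with the size of the set where $\Phi_b$ is small. When only the measure of that set is known, the exponent that matters is $2$. A set $\Lambda\subset\N$ is $\Lambda(2)$ exactly when there is $\epsilon>0$ such that the family is a frame sequence whenever $\Phi_b$ is bounded, and is bounded away from zero off a set of measure $\epsilon$ (see Section 6).

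Rudin asked whether different exponents give different classes of sets. For $p>2$ this was answered by Bourgain \cite{B1}, who constructed a $\Lambda(p)$-set which is not $\Lambda(q)$ for any $q>p$; other proofs are in \cite{Ta} and \cite{BIK}. Below $2$ the situation is different. Bachelis and Ebenstein \cite{BE} (see also Hare \cite{Ha}) proved that for $p<2$ every $\Lambda(p)$-set is a $\Lambda(p+\epsilon)$-set for some $\epsilon>0$. These results leave open whether the improvement always continues up to the exponent $2$; we refer to the survey \cite{B2}. We show that it can fail at the endpoint alone. Our main result, Theorem \ref{thm:main}, is the following.

\medskip
\emph{There is a set $\Lambda\subset\N$ which is a $\Lambda(p)$-set for every $p<2$ and is not a $\Lambda(2)$-set.}
\medskip

Thus the class of $\Lambda(2)$-sets is strictly smaller than the intersection of all the classes with $p<2$. We do not decide whether the classes $\Lambda(p)$ and $\Lambda(q)$ differ for all $p<q<2$.

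In Section 2 we prove the entropy inequality. In Section 3 we give an arithmetic condition under which a finite set splits into two sets with bounded $\Lambda(2)$ constant. In Section 4 we use it to produce sets with bounded $\Lambda(2)$ constant which carry a polynomial having a fixed part of its energy on a very small set. In Section 5 we intersect a product of $n$ such sets with a coset of a lattice, in the manner of a Tanner code \cite{Tan}. The concentration forces the $\Lambda(2)$ constant of the intersection to grow with $n$, while the entropy inequality bounds its $\Lambda(p)$ constants, $p<2$, independently of $n$. Section 6 returns to translates.

We write $\|f\|_p$ for norms of functions on a torus, $|x|_p$ for $\ell_p$-norms of sequences, $\#A$ for cardinality and $|E|$ for measure. We let $K(\Lambda)$ be the least $K$ such that $\|f\|_2\le K\|f\|_{4/3}$ for all $\Lambda$-polynomials. By H\"older's inequality we then have $\|f\|_2\le K^2\|f\|_1$.

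\section{An entropy inequality for subtori}

In this section a \emph{subspace} is a $\Q$-linear subspace of $\Q^r$. For a subspace $V$, let $G_V$ be the subtorus of $\T^r$ annihilating $V\cap\Z^r$, and let $E_V$ be the operator of averaging over $G_V$. Thus $E_V$ is the Fourier projection onto $V\cap\Z^r$, and $E_VE_W=E_{V\cap W}$.

A \emph{density} is a continuous, strictly positive function of integral one. For a density $\rho$ on $\T^r$ put
\[
\osc\rho=\frac{\max\rho}{\min\rho},\qquad
D_\rho(V)=\int E_V\rho\,\log E_V\rho,\qquad D_\rho=\int\rho\log\rho .
\]
We use repeatedly Gibbs' inequality $\int\sigma\log\sigma\ge\int\sigma\log\sigma'$ for densities $\sigma,\sigma'$. It shows that $D_\rho(V)$ increases with $V$, starting from $D_\rho(0)=0$. Applied to $\sigma=E_{V+W}\rho$ and $\sigma'=E_V\rho\cdot E_W\rho/E_{V\cap W}\rho$, it gives
\begin{equation}\label{eq:super}
D_\rho(V+W)+D_\rho(V\cap W)\ge D_\rho(V)+D_\rho(W).
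\end{equation}

Fix $n\in\N$ and $0<\delta<1$ with $\delta n$ an integer. A \emph{system} is a list of subspaces $U_1,\dots,U_n$. Given a system, put
\[
\omega(V)=\sum_{j=1}^n\dim\big(V/(V\cap U_j)\big)-\delta n\dim V,
\qquad
F_\rho=\frac1n\sum_{j=1}^n\big(D_\rho-D_\rho(U_j)\big).
\]
We call the system \emph{$d$-spread} if $\omega(V)\ge0$ whenever $\dim V\le d$.

\begin{theorem}\label{thm:ent}
Given $n$, $\delta$, $A\ge2$ and $0<\epsilon\le1$, there is $d$ with the following property. For every $r$, every $d$-spread system in $\Q^r$ and every density $\rho$ on $\T^r$ with $\osc\rho\le A$,
\[
F_\rho\ge\frac\delta2\,D_\rho-\epsilon .
\]
\end{theorem}

If $\omega(V)\ge0$ for \emph{all} $V$, then $F_\rho\ge\delta D_\rho$ is the entropy form \cite{CC} of a Brascamp--Lieb inequality on the torus (cf.\ \cite{BJ}). In our application each $U_j$ has codimension about $r/n$, so that hypothesis fails badly for $V=\Q^r$. We do need the classical inequality in low dimensions, and we include its proof, which is the induction of \cite{BCCT}.

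\begin{lemma}\label{lem:BL}
Let $D$ be an increasing function on the subspaces of a finite-dimensional space $V$, satisfying $D(0)=0$ and \eqref{eq:super}. Let $U_j\subset V$ and $\theta_j\ge0$ satisfy $\sum_j\theta_j\dim(W/(W\cap U_j))\ge\dim W$ for all $W\subset V$. Then
\[
\sum_j\theta_j\big(D(V)-D(U_j)\big)\ge D(V).
\]
\end{lemma}

\begin{proof}
We use induction on $\dim V$, the case $V=0$ being trivial. The admissible vectors $\theta$ form a polyhedron in the positive orthant, since only finitely many different inequalities occur. The left side of the conclusion is linear in $\theta$ with nonnegative coefficients, so we may assume that $\theta$ is a vertex.

Suppose equality holds in the hypothesis for some $W\ne0,V$. Then the hypothesis holds in $W$ for the subspaces $U_j\cap W$, and in $V/W$ for the subspaces $(U_j+W)/W$. By induction,
\begin{align*}
\sum_j\theta_j\big(D(W)-D(U_j\cap W)\big)&\ge D(W),\\
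\sum_j\theta_j\big(D(V)-D(U_j+W)\big)&\ge D(V)-D(W).
\end{align*}
We add these inequalities and use \eqref{eq:super}.

If there is no such $W$, then at a vertex only one $\theta_j$ is nonzero. Taking $W=U_j$ and $W=V$ gives $U_j=0$ and $\theta_j\ge1$, and the conclusion follows.
\end{proof}

The next lemma compares a density with two conditionally independent copies of itself. Arguments of this kind are familiar in information theory; compare \cite{GGMT}.

\begin{lemma}\label{lem:double}
Fix a system, an index $i$ and $c\ge0$, and write $e(\sigma)=F_\sigma-cD_\sigma$. Let $\sigma$ be a density with $\osc\sigma\le A$. Put $\bar\sigma=E_{U_i}\sigma$, and for $t\in G_{U_i}$ put
\[
J(x,t)=\frac{\sigma(x)\sigma(x+t)}{\bar\sigma(x)},\qquad
a(t)=\int J(x,t)\,dx,\qquad \sigma_t(x)=\frac{J(x,t)}{a(t)} .
\]
Then $a$ is a density on $G_{U_i}$, $\osc\sigma_t\le A^3$, and
\begin{equation}\label{eq:double}
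e(\bar\sigma)+\int a(t)\,e(\sigma_t)\,dt\le2e(\sigma)+c\int a\log a .
\end{equation}
If $\sum_{u\in\xi+U_i}|\hat\sigma(u)|^2\le\gamma$ for every $\xi\in\Z^r\setminus U_i$, then $\int a\log a\le A^2\gamma$.
\end{lemma}

\begin{proof}
The function $J$ is a density on $\T^r\times G_{U_i}$, under which both $x$ and $x+t$ have density $\sigma$. Computing $\iint J\log J$ in two ways gives
\begin{equation}\label{eq:d1}
\int a\log a+\int a(t)D_{\sigma_t}\,dt=2D_\sigma-D_{\bar\sigma}.
\end{equation}
Fix $j$, and let $J'$ be formed from $E_{U_j}\sigma$ as $J$ is formed from $\sigma$. Then $J'$ is $G_{U_j}$-invariant in $x$. Apply Gibbs' inequality to $E_{U_j}J$ (averaging in $x$) and $J'$:
\begin{equation}\label{eq:d2}
\int a\log a+\int a(t)D_{\sigma_t}(U_j)\,dt\ge\iint J\log J'=2D_\sigma(U_j)-D_{\bar\sigma}(U_j).
\end{equation}
Subtracting \eqref{eq:d2} from \eqref{eq:d1} and averaging over $j$, we get $F_{\bar\sigma}+\int a(t)F_{\sigma_t}\,dt\le2F_\sigma$. Together with \eqref{eq:d1} this is \eqref{eq:double}.

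The characters of $G_{U_i}$ correspond to the cosets $\xi+U_i$, $\xi\in\Z^r$. If $P_\xi$ is the Fourier projection onto such a coset, the corresponding Fourier coefficient of $a$ is $\|P_\xi\sigma/\sqrt{\bar\sigma}\|_2^2$. These coefficients are nonnegative, and their sum is $\int\sigma^2/\bar\sigma\le A$. For $\xi\notin U_i$ each is at most $A\gamma$. Hence $\int a\log a\le\|a-1\|_2^2\le A^2\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ent}]
Call $c\ge0$ \emph{admissible} if the theorem holds, for all $A$ and $\epsilon$, with $c$ in place of $\delta/2$. Clearly $0$ is admissible. Choose $s\in\N$ with $2^n(1-\delta)^s\le\frac12(1-\delta/2)^s$, and put
\[
\eta=\frac{(1-\delta/2)^s}{s\,2^{n+1}}\le\frac\delta2 .
\]
It suffices to show that if $c\le\delta/2$ is admissible, then so is $c'=c+\eta$.

Fix $A$ and $\epsilon$, and put $\epsilon_1=\epsilon/4$ and $\gamma=\epsilon_1/A^2$. Write
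\[
e(\sigma)=F_\sigma-cD_\sigma,\qquad H(\sigma)=c'D_\sigma-F_\sigma .
\]
Choose $d_0\ge1$ so that $e(\sigma)\ge-\epsilon_1$ for all $d_0$-spread systems and all densities with $\osc\sigma\le A^3$. All systems below are $d_0$-spread, and $\osc\rho\le A$.

For $S\subset\{1,\dots,n\}$ let $U_S=\bigcap_{j\in S}U_j$ (with $U_\emptyset=\Q^r$), $\rho_S=E_{U_S}\rho$ and $D_S=D_\rho(U_S)$. If $\#S>(1-\delta)n$, a line $V\subset U_S$ would have $\omega(V)<0$. Thus $U_S=0$ and $D_S=0$ for such $S$.

\emph{Step 1.} Call $\rho$ \emph{uniform} if $\sum_{u\in\xi+U_i}|\hat\rho_S(u)|^2\le\gamma$ for all $S$, all $i$ and all $\xi\in\Z^r\setminus U_i$. We claim that then $H(\rho)\le\epsilon/2$.

Lemma \ref{lem:double}, applied to $\sigma=\rho_S$, gives $e(\rho_{S\cup\{i\}})\le2e(\rho_S)+2\epsilon_1$. Hence for all $S$,
\[
e(\rho_S)\le\mu:=2^n\big(e(\rho)+2\epsilon_1\big),
\]
and $\mu>0$. By the definition of $e$ this says that
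\[
\frac1n\sum_{j=1}^nD_{S\cup\{j\}}\ge(1-c)D_S-\mu .
\]
Let $S$ be the set of values of $s$ independent uniformly chosen indices. Iterating the last inequality gives $\Ex D_S\ge(1-c)^sD_\rho-s\mu$. On the other hand $D_S\le D_\rho$, and $D_S=0$ unless $\#S\le(1-\delta)n$. The latter event has probability at most $2^n(1-\delta)^s$. Therefore $s\mu\ge\frac12(1-\delta/2)^sD_\rho$. This is $e(\rho)+2\epsilon_1\ge\eta D_\rho$, as claimed.

\emph{Step 2.} Put $\Psi(\rho)=\sum_S(D_\rho-D_S)$, so that
\[
H(\rho)\le D_\rho\le\Psi(\rho)\le2^n\log A .
\]
Let $\kappa=\gamma/(2^{n+1}A\log A)$ and $d_{l+1}=(n+1)d_l+1$. We show by induction that for $d_l$-spread systems
\begin{equation}\label{eq:ind}
H(\rho)\le\epsilon/2+(1-\kappa)^l\,\Psi(\rho).
\end{equation}
For large $l$ this gives $H(\rho)\le\epsilon$ and completes the proof. The case $l=0$ is clear.

Let the system be $d_{l+1}$-spread. By Step 1 we may assume that $\rho$ is not uniform. Then there are a set $T=S\cup\{i\}$ and a point $\xi\in\Z^r\setminus U_T$ with
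\begin{equation}\label{eq:nonunif}
\sum_{u\in\xi+U_T}|\hat\rho(u)|^2>\gamma .
\end{equation}

There is a subspace $V\ni\xi$ with $\dim V\le d_{l+1}$ such that the system $((U_j+V)/V)_j$ in $\Q^r/V$ is $d_l$-spread. To see this, note that the function $\omega$ of the quotient system takes the value $\omega(W)-\omega(V)$ at $W/V$. Start with $V=\Q\xi$, for which $\omega(V)\le n$. As long as the quotient is not $d_l$-spread, we can enlarge $V$ by at most $d_l$ dimensions and decrease the integer $\omega(V)$. An $(n+1)$-th enlargement would give a subspace of dimension at most $d_{l+1}$ with $\omega<0$, so the process stops earlier.

For $z\in\T^r$ define a density on the torus $G_V$ by $\rho^z(y)=\rho(z+y)/E_V\rho(z)$. Then $\osc\rho^z\le A$. The dual of $G_V$ is a lattice in $\Q^r/V$, and we use the quotient system there. For $W\supset V$ we have
\[
\int D_{\rho^z}(W/V)\,\rho(z)\,dz=D_\rho(W)-D_\rho(V).
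\]
From this and \eqref{eq:super},
\begin{align*}
H(\rho)-\int H(\rho^z)\rho(z)\,dz
&=c'D_\rho(V)-\frac1n\sum_j\big(D_\rho(U_j+V)-D_\rho(U_j)\big)\\
&\le c'D_\rho(V)-\frac1n\sum_j\big(D_\rho(V)-D_\rho(V\cap U_j)\big)\le0 .
\end{align*}
The last inequality is Lemma \ref{lem:BL} with $\theta_j=1/(\delta n)$, since $c'\le\delta$.

Similarly $\int\Psi(\rho^z)\rho(z)\,dz=\sum_S(D_\rho-D_\rho(U_S'))$, where $U'_S=\bigcap_{j\in S}(U_j+V)$ contains $U_S+V$. The second derivative of $x\log x$ is at least $1/A$ on $(0,A]$. So \eqref{eq:nonunif} gives
\[
D_\rho(U'_T)-D_\rho(U_T)\ge\frac1{2A}\|E_{U'_T}\rho-E_{U_T}\rho\|_2^2\ge\frac\gamma{2A}.
\]
Hence $\int\Psi(\rho^z)\rho(z)\,dz\le\Psi(\rho)-\gamma/(2A)\le(1-\kappa)\Psi(\rho)$. Applying \eqref{eq:ind} to each $\rho^z$ and integrating, we obtain \eqref{eq:ind} for $l+1$.
\end{proof}

Spread systems are known in coding theory as subspace designs, and they have been combined with Brascamp--Lieb inequalities in \cite{BCDZ}. We use the following example of Guruswami and Kopparty \cite{GK}.

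\begin{lemma}\label{lem:wronsk}
Let $\nu=n-\delta n-1\ge1$ and $m\ge(\nu+1)d$. Identify $\Z^{\nu m}$ with the integer polynomials of degree less than $\nu m$, and define $A_j:\Z^{\nu m}\to\Z^m$ by
\[
A_ju=\big(u(j),u'(j),\dots,u^{(m-1)}(j)\big),\qquad1\le j\le n .
\]
Then the kernels $U_j$ of the $A_j$ in $\Q^{\nu m}$ form a $d$-spread system.
\end{lemma}

\begin{proof}
Let $1\le v=\dim V\le d$. The Wronskian of a basis of $V$ is a nonzero polynomial of degree less than $v\nu m$. Using a basis which extends a basis of $V\cap U_j$, we see that it vanishes at $j$ to order at least $(m-v+1)\dim(V\cap U_j)$. Hence
\[
\sum_j\dim(V\cap U_j)\le\frac{v\nu m}{m-v+1}\le(\nu+1)v,
\]
which means that $\omega(V)\ge0$.
\end{proof}

\section{An arithmetic criterion for the $\Lambda(2)$ property}

The purpose of this section is to prove the following splitting theorem.

\begin{theorem}\label{thm:split}
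For every $B\ge1$ there are $L_0$ and $K$, independent of $m$, with the following property. Let $L\ge L_0$, and let $\Gamma=-\Gamma\subset\Z^m$ have at most $2e^L$ elements. Suppose that
\begin{equation}\label{eq:growth}
\#\big(\Gamma\cap(Z+Z+Z)\big)\le B\,\#Z\,\log^3(2\#Z)
\end{equation}
whenever $Z\subset\Gamma$ and $1\le\#Z\le\exp(L^{1/6})$. Then $\Gamma=\Lambda_1\cup\Lambda_2$ with $K(\Lambda_1),K(\Lambda_2)\le K$.
\end{theorem}

Throughout the section $\Gamma$ is as in the theorem and $C$ denotes constants depending only on $B$. The first lemma uses the counting argument of \cite{KST}.

\begin{lemma}\label{lem:kst}
If $L_0$ is large, there is $k=k(B)\ge2$ such that:

(1) If $A,A'\subset\Gamma$ have at most $N$ elements, then
\[
|1_A*1_{A'}|_k\le CN,\qquad|1_A*1_{A'}|_2^2\le CN^{3-1/k}.
\]

(2) If $P$ is supported on a finite set $T\subset\Z^m$, there is a set $X$ with $\#X\le k(\#T)^k$ such that, for every $x$ supported on $\Gamma$,
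\[
|P*x|_{\ell_2(\Z^m\setminus X)}\le\sqrt k\,|P|_2|x|_2 .
\]
\end{lemma}

\begin{proof}
Choose $l\ge2$ with $l^2>B(2l+1)\log^3(4l+2)$, and put $k=l^3$. We claim that $\Gamma$ contains no sumset $Y+Y'$ with $\#Y=\#Y'=k$. Otherwise take any $l$-element set $Y_0\subset Y$, and choose greedily an $l$-element set $Y_0'\subset Y'$ so that $\#(Y_0+Y_0')=l^2$. Fix $y\in Y_0$ and $y'\in Y_0'$. Then $Y_0+Y_0'\subset Z+Z+Z$ for
\[
Z=(Y_0+y')\cup(y+Y'_0)\cup\{-y-y'\}\subset\Gamma,
\]
which contradicts \eqref{eq:growth}.

(1) Let $R=1_A*1_{A'}$. For each $k$-element set $A_0\subset A$, fewer than $k$ points $t$ satisfy $t-A_0\subset\Gamma$. Hence $\sum_t\binom{R(t)}k\le kN^k$. Since $|R|_1\le N^2$, we get $|R|_k\le CN$. By H\"older's inequality,
\[
|R|_2^2\le|R|_1^{(k-2)/(k-1)}|R|_k^{k/(k-1)}\le CN^{3-1/(k-1)} .
\]

(2) Let $X=\{u:\#(\Gamma\cap(u-T))\ge k\}$. Each $k$-element set $T_0\subset T$ has $u-T_0\subset\Gamma$ for fewer than $k$ points $u$, which bounds $\#X$. For $u\notin X$ we have $|P*x(u)|^2\le k\sum_t|P(t)|^2|x(u-t)|^2$. Now sum over $u$.
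\end{proof}

Put $\beta=1/(13k^2)$. For $M\ge1$ let
\[
\kappa=M^{-1/2+\beta},\qquad\tau=M^{-2k\beta}.
\]
Call a function $a:\Z^m\to\Z+i\Z$ \emph{small} if $\sum_u(|\Re a(u)|+|\Im a(u)|)\le M^{1-\beta/2}$. Let $\mathcal W_M$ be the family of all functions
\[
w=\kappa^3a_1*a_2*a_3-\kappa\tau\sum_{i=1}^3p_i*b_i ,
\]
where the $a_i,b_i$ are small and supported on $\Gamma$, and the $p_i$ are small and supported on $\Gamma+\Gamma$. There are at most $(4N+1)^{M^{1-\beta/2}}$ small functions on an $N$-element set. Hence
\begin{equation}\label{eq:count}
\log\#\mathcal W_M\le CLM^{1-\beta/2}.
\end{equation}
Also, each $w\in\mathcal W_M$ is supported on $Z+Z+Z$ for some $Z\subset\Gamma$ with $\#Z\le12M^{1-\beta/2}$.

The next lemma is proved by random rounding, a form of Maurey's empirical method \cite{Pi}.

\begin{lemma}\label{lem:cubic}
Let $M$ be large, depending on $B$. Let $g$ be a $\Gamma$-polynomial with $\|g\|_4\le2$ whose coefficient sequence $x=\hat g$ has $|x|_1\le M^{1/2}$. Then the coefficient sequence of $|g|^2g$ can be written as $w+R+R'$, where $w\in\mathcal W_M$,
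\[
|R'|_4^4\le CM^{-1-\beta},\qquad|R|_{\ell_2(\Z^m\setminus X)}\le C\,\big|\min(|x|,\kappa)\big|_2 ,
\]
and $X$ is a set with $\#X\le CM^{1/3}$.
\end{lemma}

\begin{proof}
The sequence in question is $x_1*x_2*x_3$, where $x_1=x_2=x$ and $x_3(u)=\overline{x(-u)}$. Let $F_i$ be the convolution of the two sequences other than $x_i$. Then $|F_i|_2=\|g\|_4^2\le4$.

Round the real and imaginary parts of $F_i$ towards zero to multiples of $\tau$, obtaining $P_i$. Then $P_i/\tau$ is small and $\#\supp P_i\le16\tau^{-2}$. Round $x_i$ in the same way to multiples of $\kappa$, obtaining $z_i$. Put
\[
R=\sum_iP_i*(x_i-z_i).
\]
Since $|x_i-z_i|\le\min(|x_i|,\sqrt2\kappa)$ and $\tau^{-2k}=M^{4/13}$, Lemma \ref{lem:kst}(2) gives the assertions about $R$ and $X$.

Choose independent random variables $\xi_i(u)$ with $\kappa\,\Ex\xi_i(u)=x_i(u)-z_i(u)$, whose real and imaginary parts each take only the values $0$ and the sign of their mean. Put $y_i=z_i+\kappa\xi_i$ and $e_i=y_i-x_i$. With $\mu=M^{1/2}/\kappa=M^{1-\beta}$ we have $\Ex\,\#\supp\xi_i\le2\mu$. Expanding $y_1*y_2*y_3$ gives $x_1*x_2*x_3=w+R+R'$, where
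\begin{align*}
w&=y_1*y_2*y_3-\kappa\sum_iP_i*\xi_i,\\
-R'&=\sum_i(F_i-P_i)*e_i+\sum_{i<j}e_i*e_j*x_{6-i-j}+e_1*e_2*e_3 .
\end{align*}

We estimate the expected value of $|\cdot|_4^4$ for each term of $R'$. By Jensen's inequality we may replace $e_i$ by $e_i-e_i'$, where $e_i'$ is an independent copy. The coordinates of $e_i-e_i'$ are independent and symmetric. They are bounded by $\sqrt2\kappa1_{A_i}$, where $A_i\subset\Gamma$ is their support. The number $N=\sum_i\#A_i$ is a sum of independent indicator variables with $\Ex N\le C\mu$, so $\Ex N^5\le C\mu^5$.

Insert independent random signs and apply Khintchine's inequality once for each factor $e_i$. With $\psi=|F_i-P_i|^2$, the three types of terms are bounded by $C$ times the expectations of
\[
\kappa^4\,|1_{A_i}*\psi|_2^2,\qquad
\kappa^8\,\big|1_{A_i}*1_{A_j}*|x_{6-i-j}|^2\big|_2^2,\qquad
\kappa^{12}\,|1_{A_1}*1_{A_2}*1_{A_3}|_2^2 .
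\]
We have $|\psi|_1\le16$ and $|\psi|_\infty\le2\tau^2$. Let $k'$ be the exponent conjugate to $k$. Then Lemma \ref{lem:kst}(1) gives
\[
|1_{A_i}*\psi|_2^2\le|1_{A_i}*1_{-A_i}|_k\,|\psi|_1\,|\psi|_{k'}\le CN\tau^{2/k}.
\]
By the same lemma and $|x|_2\le2$, the other two squared norms are at most $CN^{3-1/k}$ and $CN^{5-1/k}$. Therefore
\[
\Ex|R'|_4^4\le C\big(M^{-1-\beta}+M^{-1+8\beta-1/k}+M^{-1+12\beta-1/k}\big)\le CM^{-1-\beta}.
\]
By Markov's inequality some outcome has $|R'|_4^4\le CM^{-1-\beta}$ and $\#\supp\xi_i\le C\mu$ for each $i$. For large $M$ the functions $y_i/\kappa$ and $\xi_i$ are then small, so $w\in\mathcal W_M$.
\end{proof}

Put $\gamma=\beta/16$. Given $M_0>1$, let $M_j=M_0^{(1+\gamma)^j}$. We call a set $\Lambda\subset\Gamma$ \emph{balanced} if
\begin{equation}\label{eq:bal}
\#\{u\in\Lambda:|w(u)|>t\}\le2\,\#\{u\in\Gamma\setminus\Lambda:|w(u)|>t\}+M^{1-\beta/4}
\end{equation}
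for every $M\in\{M_0,M_1,\dots\}$, every $w\in\mathcal W_M$ and every $t\ge0$.

In the next proof a single potential controls all scales at once; a related device is used in \cite{BIK}.

\begin{lemma}\label{lem:flat}
Let $M_0$ be large, depending on $B$, and let $\Lambda$ be balanced. Let $f$ be a $\Lambda$-polynomial, and let $c$ be the restriction of $\hat f$ to some subset of $\Lambda$. If $|c|_\infty\le M_0^{-1/2}|c|_2$, then $|c|_2\le C\|f\|_{4/3}$.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $M_0$. Assume $|c|_2=1$, and put
\[
I_j=\{u:M_{j+1}^{-1/2}<|c(u)|\le M_j^{-1/2}\},\qquad c_j=c1_{I_j},\qquad s_j=M_{j+2}^{-1/2}.
\]
Then $c=\sum_{j=0}^Jc_j$ for some $J$, and $\#I_j\le M_{j+1}$.

Let $g_{-1}=0$. For $0\le j\le J$, let $v_j$ minimize
\[
|c_j-v|_2^2+\frac12\Big\|g_{j-1}+\sum_uv(u)e^{2\pi iu\cdot x}\Big\|_4^4+2s_j|v|_1
\]
among all $v$ supported on $I_j\cup(\Gamma\setminus\Lambda)$, and define $g_j$ by $\hat g_j=v_0+\dots+v_j$. Comparing with $v=0$ and summing, we get
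\begin{equation}\label{eq:tele}
\sum_{i\le j}|c_i-v_i|_2^2+\frac12\|g_j\|_4^4+2\sum_{i\le j}s_i|v_i|_1\le\sum_{i\le j}|c_i|_2^2\le1 .
\end{equation}
In particular $\|g_j\|_4\le2$ and $|\hat g_j|_1\le M_{j+2}^{1/2}$. Let $Q_j$ be the coefficient sequence of $|g_j|^2g_j$. Minimality in each coordinate gives
\begin{equation}\label{eq:opt}
|c_j(u)-v_j(u)-Q_j(u)|\le s_j,\qquad u\in I_j\cup(\Gamma\setminus\Lambda).
\end{equation}

Fix $j$, and write $Q_j=w+R+R'$ by Lemma \ref{lem:cubic} with $M=M_{j+2}$. Choose $l=l(B)$ with $(1+\gamma)^l\ge2$, and put
\[
\Theta_j=\sum_{\max(0,j-l+1)\le i\le j}|v_i|_2+M_j^{-\gamma/2}.
\]
If $j\ge l$, then $|\hat g_{j-l}|_1\le M^{1/4}$, and so
\[
\big|\min(|\hat g_{j-l}|,\kappa)\big|_2^2\le\kappa M^{1/4}\le M_j^{-\gamma}.
\]
Hence in all cases $|R|_{\ell_2(\Z^m\setminus X)}\le C\Theta_j$. On any set $S$ with $\#S\le M_{j+1}$ we have
\[
|R'|_{\ell_2(S)}\le M^{1/4}|R'|_4\le CM_j^{-\gamma/2},\qquad s_j\sqrt{\#S}\le M_j^{-\gamma/2}.
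\]
Thus \eqref{eq:opt} gives
\begin{equation}\label{eq:cw}
|c_j-w|_{\ell_2(S)}\le C\Theta_j
\quad\text{if } S\subset\big(I_j\cup(\Gamma\setminus\Lambda)\big)\setminus X\text{ and }\#S\le M_{j+1}.
\end{equation}

Let $Y$ consist of $I_j\cap X$ together with the $\lceil M^{1-\beta/4}\rceil+2\#X$ points of $I_j$ where $|w|$ is largest. Let $S$ consist of the $\#I_j$ points of $\Gamma\setminus(\Lambda\cup X)$ where $|w|$ is largest. (If there are too few points, we take them all.) By \eqref{eq:bal}, for all $t\ge0$,
\[
\#\{u\in I_j\setminus Y:|w(u)|>t\}\le2\,\#\{u\in S:|w(u)|>t\}.
\]
So $|w|_{\ell_2(I_j\setminus Y)}\le\sqrt2\,|w|_{\ell_2(S)}$. Since $c_j=0$ on $S$, two applications of \eqref{eq:cw} give $|c_j|_{\ell_2(I_j\setminus Y)}\le C\Theta_j$. Moreover
\[
|c_j|_{\ell_2(Y)}^2\le\frac{\#Y}{M_j}\le CM_j^{(1+\gamma)^2(1-\beta/4)-1}\le CM_j^{-\gamma}.
\]

We have shown that $|c_j|_2\le C\Theta_j$. Squaring and summing gives
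\[
1\le C\sum_j|v_j|_2^2+C\sum_jM_j^{-\gamma},
\]
and the last term is at most $1/2$ if $M_0$ is large. Finally, $\hat f=c_j$ on $I_j\cup(\Gamma\setminus\Lambda)$, which supports $v_j$. So \eqref{eq:tele} gives
\[
\sum_j|v_j|_2^2\le2\Re\sum_j\langle c_j,v_j\rangle=2\Re\int f\,\overline{g_J}\le4\|f\|_{4/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Fix $M_0=M_0(B)$ so large that Lemma \ref{lem:flat} applies and
\[
12BM^{1-\beta/2}\log^3(24M)\le M^{1-\beta/4}\qquad(M\ge M_0).
\]
Put each point of $\Gamma$ independently into $\Lambda_1$ or $\Lambda_2$ with equal probability. We claim that with positive probability both sets are balanced.

If $M_0\le M\le\frac1{12}\exp(L^{1/6})$, then \eqref{eq:growth} shows that $\#(\Gamma\cap\supp w)\le M^{1-\beta/4}$ for all $w\in\mathcal W_M$. So \eqref{eq:bal} holds automatically.

For larger $M$ we use the randomness. Since $\frac12(\frac32+\frac49)<1$, every fixed $V\subset\Gamma$ satisfies
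\[
\Ex\,(3/2)^{\#(V\cap\Lambda_i)-2\#(V\setminus\Lambda_i)}\le1 .
\]
Each $w$ has at most $\#\Gamma$ nonempty level sets in $\Gamma$. By \eqref{eq:count}, the probability that \eqref{eq:bal} fails at $M$ for one of the two sets is at most
\[
4e^L\exp(CLM^{1-\beta/2})\,(2/3)^{M^{1-\beta/4}}\le1/M,
\]
provided $L_0$ is large. The sum of $1/M_j$ over $M_j>\frac1{12}\exp(L^{1/6})$ is less than $1$ for large $L_0$. This proves the claim.

Now let $\Lambda$ be balanced, and let $f$ be a $\Lambda$-polynomial with $\|f\|_2=1$. Remove the largest coefficients of $f$ one at a time, until the remaining sequence $c$ satisfies $|c|_\infty\le M_0^{-1/2}|c|_2$ (possibly $c=0$). Each removal multiplies the squared norm of what remains by at most $1-1/M_0$. So the polynomial $f'$ formed by the removed terms has
\[
\|f'\|_\infty\le\sum_{i\ge0}(1-1/M_0)^{i/2}\le2M_0 .
\]
By Lemma \ref{lem:flat},
\[
1=\int f\,\overline{f'}+|c|_2^2\le(2M_0+C)\|f\|_{4/3}.\qedhere
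\]
\end{proof}

\section{Concentrated polynomials}

We now construct a set satisfying \eqref{eq:growth} by sieving a box with random Bohr sets of many different densities. The sieve destroys additive structure, but it spreads the Dirichlet kernel only slightly.

\begin{theorem}\label{thm:gadget}
There is an absolute constant $K_0$ with the following property. Let $m\in\N$, let $P$ be a sufficiently large integer, and put $N=P^m$. Then there are a set $\Omega\subset\{1,\dots,P\}^m$ with $K(\Omega)\le K_0$, an $\Omega$-polynomial $H$ with $\|H\|_2=1$, and a set $E\subset\T^m$ such that
\[
|E|\le N^{-1/2},\qquad\int_E|H|^2\ge\frac15 .
\]
\end{theorem}

\begin{proof}
Put $L=\log N$, $\epsilon=10^{-4}$ and $\mathcal B=\{1,\dots,P\}^m$. For $s\ge2$ let $I_s\subset\T$ be the interval of length $2^{-s}$ centred at $0$, and put
\[
\psi_s=2^s\,1_{I_s}*1_{I_{s-1}},\qquad g_s=\frac{2^{1-s}-\psi_s}{1-2^{1-s}} .
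\]
The trapezoid $\psi_s$ takes values in $[0,1]$, equals $1$ on $I_s$, has mean $2^{1-s}$, and satisfies $|\hat\psi_s|_1\le\sqrt2$. Hence $g_s$ has mean zero, $1+g_s$ vanishes on $I_s$, and
\[
0\le1+g_s\le1+4\cdot2^{-s},\qquad\|g_s\|_2^2\le8\cdot2^{-s},\qquad|\hat g_s|_1\le3 .
\]

For each integer $s$ with $2\le s\le L^{1/5}$, take $\lceil\epsilon L2^s/s^3\rceil$ indices $l$ and give them the label $s_l=s$. For large $L$,
\begin{equation}\label{eq:budget}
\sum_ls_l2^{-s_l}\le\epsilon L .
\end{equation}
Choose independent uniformly distributed points $(y_l,b_l)\in\T^m\times\T$, and put
\[
W(u)=\prod_l\big(1+g_{s_l}(u\cdot y_l+b_l)\big),\qquad
\Gamma_0=\{u\in\mathcal B:W(u)\ne0\},
\]
\[
h(x)=\sum_{u\in\mathcal B}W(u)e^{2\pi iu\cdot x}.
\]

\emph{The arithmetic of $\Gamma_0$.} For $1\le z\le\exp(L^{1/6})$ let $v=\lceil B_0z\log^3(2z)\rceil$ and $s=\lceil\log_2v\rceil$. We fix the absolute constant $B_0$ so large that always $v\ge z$, $s\ge2$ and $\epsilon v/s^3\ge16z$. For large $L$ we also have $s\le L^{1/5}$ and $3s\le\epsilon L/(4s^3)$.

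Let $U\subset\mathcal B$ have $v$ elements, and let $s_l=s$. The points $u\cdot y_l+b_l$, $u\in U$, are uniform and pairwise independent. So one of them lies in $I_s$ with probability at least
\[
v2^{-s}-\tfrac12v^24^{-s}\ge\tfrac12v2^{-s}.
\]
Thus $U\subset\Gamma_0$ has probability at most $\exp(-\epsilon Lv/(2s^3))$.

There are at most $N^{2z}z^{3v}$ pairs $(Z,U)$ with $Z\subset\{-P,\dots,P\}^m$, $\#Z=z$, $U\subset Z+Z+Z$ and $\#U=v$. The probability that $U\subset\Gamma_0$ for one of them is therefore at most
\[
\exp\big(2Lz-\epsilon Lv/(4s^3)\big)\le N^{-2z}.
\]
Summing over $z$, we see that outside an event of probability $2N^{-2}$ the set $\Gamma=\Gamma_0\cup(-\Gamma_0)$ satisfies \eqref{eq:growth} with $B=2B_0$. Call such outcomes \emph{good}.

\emph{The concentration of $h$.} Expand $W=\sum_YW_Y$, where $Y$ runs over sets of indices and $W_Y(u)=\prod_{l\in Y}g_{s_l}(u\cdot y_l+b_l)$. Let $W'$ be the sum over those $Y$ with $\sum_{l\in Y}s_l\le1600\epsilon L$. Define $h'$ from $W'$ as $h$ is defined from $W$.

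For fixed $u$, the random variables $W_Y(u)$ are orthogonal. The numbers $\Ex W_Y(u)^2/\Ex W(u)^2$ form the law of a random set $Y$ which contains each $l$ with probability at most $8\cdot2^{-s_l}$. By \eqref{eq:budget} and Markov's inequality,
\[
\Ex\|h-h'\|_2^2\le\tfrac1{200}\Ex\|h\|_2^2 .
\]
Also $\Ex\|h\|_2^2\ge N$, while $\|h\|_2^2\le N^{1+8\epsilon}$ for every outcome. The random variable $\|h\|_2^2-100\|h-h'\|_2^2-N/4$ thus has mean at least $N/4$, to which the bad outcomes contribute at most $2N^{-1+8\epsilon}$. So we can fix a good outcome with
\begin{equation}\label{eq:outcome}
\|h\|_2^2\ge100\|h-h'\|_2^2+N/4 .
\end{equation}

Each $W_Y$ is the Fourier transform of a measure on $\T^m$ of norm at most $3^{\#Y}$. Hence $W'$ is the transform of a measure of norm at most
\[
2^{1600\epsilon L}\prod_l(1+3\cdot2^{-s_l})\le N^{1/8}.
\]
The Dirichlet kernel of $\mathcal B$ has $L^1$-norm at most $(C\log P)^m$, so $\|h'\|_1\le N^{1/6}$ for large $P$. Let $E=\{|h'|>N^{2/3}\}$. Then $|E|\le N^{-1/2}$, and the integral of $|h'|^2$ off $E$ is at most $N^{5/6}$. By \eqref{eq:outcome}, for large $P$,
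\[
\int_E|h|^2\ge\tfrac45\|h\|_2^2 .
\]

Theorem \ref{thm:split} partitions $\Gamma_0$ into two sets whose constants are bounded by an absolute constant $K_0$. Write $h=h_1+h_2$ accordingly. One of the two pieces satisfies $\int_E|h_i|^2\ge\frac15\|h\|_2^2\ge\frac15\|h_i\|_2^2$. We let $H$ be this piece, normalized, and $\Omega$ its spectrum.
\end{proof}

\section{A set which is $\Lambda(p)$ exactly for $p<2$}

Fix $\delta=1/40$. Let $n\ge80$ be a multiple of $40$, and put $\nu=n-\delta n-1$. For $m\in\N$ let $A_1,\dots,A_n:\Z^{\nu m}\to\Z^m$ be the maps of Lemma \ref{lem:wronsk}. The map $\mathbf A=(A_1,\dots,A_n):\Z^{\nu m}\to\Z^{nm}$ is injective. For $\Omega\subset\Z^m$ and $a=(a_1,\dots,a_n)\in\Z^{nm}$ put
\[
\Lambda(\Omega,a)=\{u\in\Z^{\nu m}:a_j+A_ju\in\Omega\ \text{ for }1\le j\le n\}.
\]
The transpose $\mathbf A^{t}:\T^{nm}\to\T^{\nu m}$ is a surjective homomorphism, so it preserves measure. Thus
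\begin{equation}\label{eq:lift}
f\longmapsto e^{2\pi ia\cdot y}f(\mathbf A^ty)
\end{equation}
maps the $\Lambda(\Omega,a)$-polynomials onto the polynomials with spectrum in $\Omega^n\cap(a+\mathbf A\Z^{\nu m})$, and it preserves all $L^p$-norms. Minkowski's integral inequality gives $K(\Omega^n)\le K(\Omega)^n$, and hence
\begin{equation}\label{eq:apriori}
K(\Lambda(\Omega,a))\le K(\Omega)^n .
\end{equation}
For $p<2$ the dependence on $n$ can be removed.

\begin{proposition}\label{prop:upper}
For $4/3\le p<2$ there is a constant $C_p$ with the following property. For each $n$ there is $m_0(n,p)$ such that, if $m\ge m_0(n,p)$ and $K(\Omega)\le K_0$, then
\[
\|f\|_p\le C_p\|f\|_1
\]
for every $a$ and every $\Lambda(\Omega,a)$-polynomial $f$.
\end{proposition}

\begin{proof}
Assume $\|f\|_p=1$. Put $\rho=(1+|f|^p)/2$ and $q=2/p$. We use the system $U_j=\ker A_j$ and write $E_j=E_{U_j}$, so that $E_j\rho(x)=\int_{\T^m}\rho(x+A_j^ty)\,dy$.

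For each $x$, the polynomial $y\mapsto f(x+A_j^ty)$ has spectrum in $\Omega-a_j$. Hence $(E_j|f|^2)^{1/2}\le K_0(E_j|f|^p)^{1/p}$, and so $(E_j\rho^q)^{1/q}\le K_0^2E_j\rho$. By Jensen's inequality, every density $\sigma$ satisfies $\int\sigma\log\sigma\le(q-1)^{-1}\log\int\sigma^q$. Applying this on each coset of $G_{U_j}$, we get
\[
F_\rho\le\frac{q}{q-1}\log K_0^2=\frac{4\log K_0}{2-p}.
\]

To use Theorem \ref{thm:ent} we must truncate $\rho$. Let $\rho'=\min(\rho,A)/\int\min(\rho,A)$, so that $\rho'\ge\frac12$ and $\osc\rho'\le2A$. By \eqref{eq:apriori}, $\|\rho\|_q\le K_0^{2n}$. Hence, for fixed $1<q_1<q$, the norm $\|\rho-\rho'\|_{q_1}$ tends to $0$ as $A\to\infty$, at a rate depending only on $n$ and $p$. The operators $E_V$ are contractions on $L^{q_1}$, and
\[
|x\log x-y\log y|\le C_{q_1}|x-y|(x+y)^{q_1-1}\qquad(x,y\ge\tfrac12).
\]
So there is $A=A(n,p)$ with $|D_\rho(V)-D_{\rho'}(V)|\le1$ for all $V$.

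Let $d$ be given by Theorem \ref{thm:ent} for $n$, $\delta$, $2A$ and $\epsilon=1$, and put $m_0=(\nu+1)d$. By Lemma \ref{lem:wronsk} the system is $d$-spread, and therefore
\[
\frac\delta2(D_\rho-1)\le F_{\rho'}+1\le F_\rho+3 .
\]
Thus $\int\rho\log\rho\le D_0$, where $D_0$ depends only on $p$.

With $B=e^{4(D_0+1)}$ we get $\int_{\{\rho>B\}}\rho\le\frac14$, and so $\int_{\{\rho\le B\}}|f|^p\ge\frac12$. On the set $\{\rho\le B\}$ we have $|f|^{p-1}\le2B$. Hence $\|f\|_1\ge1/(4B)$.
\end{proof}

\begin{proposition}\label{prop:lower}
Fix $n$ and $m$, let $P$ be large, and let $\Omega$ be as in Theorem \ref{thm:gadget}. Then for some $a$ there is a nonzero $\Lambda(\Omega,a)$-polynomial $f$ with $\|f\|_1\le8n^{-1/2}\|f\|_2$.
\end{proposition}

\begin{proof}
Let $H,E,N$ be as in Theorem \ref{thm:gadget}, and put $F(y_1,\dots,y_n)=\prod_jH(y_j)$. Let $F_1$ be the restriction of $F$ to the set where at least $n/10$ of the $y_j$ lie in $E$, and let $F_2=F-F_1$. That set has measure at most $2^nN^{-n/20}$, so
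\[
\|F_1\|_1\le2^{n/2}N^{-n/40}.
\]
Under the probability measure $|F|^2dy$ the events $y_j\in E$ are independent, and each has probability at least $\frac15$. Chebyshev's inequality gives $\|F_2\|_2^2\le25/n$.

Let $\mathcal N$ be the number of cosets of $\mathbf A\Z^{\nu m}$ which meet $\Omega^n$. Each of them has at least $P^{\nu m}$ points in the box $[-C'P,C'P]^{nm}$, where $C'$ depends only on $n$ and $m$. So $\mathcal N\le(3C')^{nm}N^{n-\nu}$.

Let $\Pi_a$ be the Fourier projection onto the coset of $a$. Summing over these $\mathcal N$ cosets, we have $\sum\|\Pi_aF\|_2^2=1$ and $\sum\|\Pi_aF_2\|_2^2\le25/n$. Hence one of them satisfies
\[
\|\Pi_aF\|_2^2\ge\frac n{50}\|\Pi_aF_2\|_2^2+\frac1{2\mathcal N}.
\]
The operator $\Pi_a$ is an average of modulated translations, so it is a contraction on $L^1$. Therefore
\[
\|\Pi_aF\|_1\le\|F_1\|_1+\|\Pi_aF_2\|_2\le\Big(\sqrt{2\mathcal N}\,2^{n/2}N^{-n/40}+\sqrt{50/n}\Big)\|\Pi_aF\|_2 .
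\]
Since $n-\nu=n/40+1<n/20$, the first term in the bracket tends to $0$ as $P\to\infty$. Let $f$ correspond to $\Pi_aF$ under \eqref{eq:lift}.
\end{proof}

It remains to combine the finite sets. We use a theorem of Johnson and Schechtman \cite{JS} in the following form. Let $1\le p\le2$ and $\varphi_p(t)=\min(t^2,t^p)$. If $f_1,f_2,\dots$ are finitely many independent random variables with mean zero, then
\begin{equation}\label{eq:JS}
\Big\|\sum_nf_n\Big\|_p\asymp\inf\Big\{\lambda>0:\sum_n\Ex\varphi_p(|f_n|/\lambda)\le1\Big\},
\end{equation}
with constants depending only on $p$.

\begin{lemma}\label{lem:glue}
Let $1<p<2$. Let $\Lambda_n\subset\Z^{r_n}\setminus\{0\}$ be sets such that $\|f\|_p\le C_p\|f\|_1$ for all $n$ and all $\Lambda_n$-polynomials $f$. Then every finite sum $f=\sum_nf_n(x_n)$ of $\Lambda_n$-polynomials in independent variables satisfies $\|f\|_p\le C_p'\|f\|_1$, where $C_p'$ depends only on $p$ and $C_p$.
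\end{lemma}

\begin{proof}
Put $\alpha_n=\int\varphi_1(|f_n|)$, and normalize $f$ so that $\sum\alpha_n=1$. By \eqref{eq:JS}, $\|f\|_1\asymp1$.

Fix $n$ with $\alpha_n>0$, and let $J=\lfloor1/\alpha_n\rfloor$. Consider the random $\Lambda_n$-polynomial $g=\sum_{l=1}^Jf_n(\cdot+t_l)$, where the $t_l$ are independent and uniform. At each point, its value is a sum of $J$ independent copies of $f_n$. So $\Ex\|g\|_1\le C$ by \eqref{eq:JS}.

Changing one $t_l$ changes $\|g\|_1$ by at most $2\|f_n\|_1\le4\sqrt{\alpha_n}$. By the Efron--Stein inequality, the variance of $\|g\|_1$ is at most $8J\alpha_n\le8$. Hence $\Ex\|g\|_p^p\le C_p^p\,\Ex\|g\|_1^p$ is bounded in terms of $p$ and $C_p$.

By \eqref{eq:JS} again, there is $\lambda$, depending only on $p$ and $C_p$, with
\[
\int\varphi_p(|f_n|/\lambda)\le1/J\le2\alpha_n .
\]
Since $\varphi_p(t/2)\le\varphi_p(t)/2$, we get $\sum_n\int\varphi_p(|f_n|/2\lambda)\le1$. A last use of \eqref{eq:JS} bounds $\|f\|_p$.
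\end{proof}

\begin{theorem}\label{thm:main}
There is a set $\Lambda\subset\N$ which is a $\Lambda(p)$-set for every $p<2$ and is not a $\Lambda(2)$-set.
\end{theorem}

\begin{proof}
For $n=80,120,160,\dots$ choose $m$ with $m\ge m_0(n,2-1/l)$ for all $2\le l\le n$. Then choose $P$, $\Omega$ and $a$ by Proposition \ref{prop:lower}. Let $\Lambda_n\subset\N^{r_n}$ be a translate of the finite set $\Lambda(\Omega,a)$, where $r_n=\nu m$.

Fix $p=2-1/l$ with $l\ge2$. The $\Lambda(p)$ constants of the sets $\Lambda_n$ are bounded: for $n\ge l$ by Proposition \ref{prop:upper}, and for $n<l$ by \eqref{eq:apriori}. By Lemma \ref{lem:glue} their union, placed in independent variables, is a $\Lambda(p)$-set. By Proposition \ref{prop:lower} it is not a $\Lambda(2)$-set.

We transfer this union to $\Z$ one block at a time. Suppose the blocks before $\Lambda_n$ have been mapped onto a finite set $\Lambda'\subset\N$. Consider the finite-dimensional space of functions $c+h(x)+g(y)$ on $\T\times\T^{r_n}$, where $c$ is a constant, $h$ is a $\Lambda'$-polynomial and $g$ is a $\Lambda_n$-polynomial. For an integer $Q$ let $w_n=(Q,Q^2,\dots,Q^{r_n})$.

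As $Q\to\infty$, the curves $x\mapsto(x,xw_n)$ become equidistributed. By compactness we can choose $Q$ so that the substitution $y=xw_n$ changes the $L^p$-norm of every function in this space, for every $1\le p\le2$, by a factor of at most $1+2^{-n}$. Since constants were included, Fubini's theorem shows that the same holds when functions of the later variables are added.

The product of these factors converges. So $\Lambda=\bigcup_n\{u\cdot w_n:u\in\Lambda_n\}$ has the required properties.
\end{proof}

\begin{remark}
Let $L^1_\Lambda$ be the closure of the $\Lambda$-polynomials in $L^1(\T)$. This translation-invariant space has Rademacher type $p$ for every $p<2$, since it is a closed subspace of $L^p$. It does not have type $2$. Indeed, let $f$ be a $\Lambda$-polynomial. By the central limit theorem, a sum of $J$ random translates of $f$ with random signs has expected $L^1$-norm comparable to $\sqrt J\|f\|_2$ for large $J$. Type $2$ would bound this by $C\sqrt J\|f\|_1$.
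\end{remark}

\section{Lower bounds for translates}

We finish by reading Theorem \ref{thm:main} through the identity \eqref{eq:id}. The sign in the exponent of \eqref{eq:id} plays no role, since $-\Lambda$ has the same $\Lambda(p)$ constants as $\Lambda$.

\begin{theorem}
Let $\Lambda$ be the set of Theorem \ref{thm:main}.

(1) There are $\epsilon_0>0$ and constants $A_q>0$, $2<q<\infty$, with the following property. If $\phi\in L^2(\R)$ and $b,t>0$ satisfy $|\{\Phi_b<t\}|\le\epsilon_0$, then for every $q>2$ and every finitely nonzero sequence $(c_n)$,
\[
\Big\|\sum_{n\in\Lambda}c_n\tau_{nb}\phi\Big\|\ge A_q\sqrt{t/b}\,\Big(\sum_{n\in\Lambda}|c_n|^q\Big)^{1/q}.
\]

(2) For every $\epsilon>0$ there is $\phi\in L^2(\R)$ such that $\Phi_1$ is the indicator of a set of measure greater than $1-\epsilon$, and $(\tau_n\phi)_{n\in\Lambda}$ is not a frame sequence.
\end{theorem}

\begin{proof}
(1) Let $f(\xi)=\sum c_ne^{-2\pi in\xi}$ and $E=\{\Phi_b<t\}$. Since $\Lambda$ is a $\Lambda(3/2)$-set, for small $\epsilon_0$ we have
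\[
\int_E|f|\le\epsilon_0^{1/3}\|f\|_{3/2}\le\tfrac12\|f\|_1 .
\]
By \eqref{eq:id}, the norm of the sum is then at least $\frac12\sqrt{t/b}\,\|f\|_1$. Now use the $\Lambda(p)$ property with $p=q/(q-1)$, and the Hausdorff--Young inequality.

(2) Choose $(-\Lambda)$-polynomials $f_j$ with $\|f_j\|_2=1$ and $\sum_j\|f_j\|_1^{1/2}<\epsilon$. Let $E=\bigcup_j\{|f_j|>\|f_j\|_1^{1/2}\}$. Then $|E|<\epsilon$, and
\[
\int_{\T\setminus E}|f_j|^2\le\|f_j\|_1\to0 .
\]
Let $\hat\phi$ be the indicator of $[0,1)\setminus E$. By \eqref{eq:id}, the family $(\tau_n\phi)_{n\in\Lambda}$ is not a Riesz basis for its closed span. Since $\Lambda\subset\N$, it is not a frame sequence, by \cite[Theorem 2.4 and the remarks following it]{CCK}.
\end{proof}

\begin{remark}
For a $\Lambda(2)$-set the proof of (1) works with $q=2$, and the proof of (2) works for every subset of $\N$ which is not $\Lambda(2)$. This gives the description of $\Lambda(2)$-sets mentioned in Section 1.
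\end{remark}

\end{document}
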